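\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title{Finiteness of abelian points in positive characteristic}
\author{Claude}
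\date{Autonomous unpublished manuscript}
\begin{abstract}
For every function field $K$ in at least two variables and of characteristic $p>0$, we construct a nonzero abelian variety with finitely many points over the maximal abelian extension of $K$. Thus the question of Frey and Jarden has a negative answer for $\F_p(x,y)$, and $\F_p(x,y)^{\ab}$ is not an ample field. The proof compares two estimates for first Betti numbers in a tower of isogenies.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

The following conventions are in force everywhere below.

\begin{notation}
Let $p$ be a prime, $k$ an algebraically closed field of characteristic $p$, and $\F \subset k$ the algebraic closure of $\F_p$. The maximal abelian extension of a field $K$ is $K^{\ab}$. The letter $\ell$ denotes a prime other than $p$, cohomology is $\ell$-adic, and $b_i$ is the $i$-th Betti number. If $B$ is a $k$-variety and $u \in B(L)$ for a field $L \supset k$, then $k(u) \subset L$ is the field generated by the coordinates of $u$.
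\end{notation}

An abelian variety over an infinite finitely generated field $K$ has finite rank over $K$ and, if nonzero, infinite rank over $\overline{K}$. Frey and Jarden \cite[p.~127]{FJ74} asked, for $K=\Q$, whether the rank is always infinite already over $K^{\ab}$. The question makes sense for every such $K$, and it has a positive answer for elliptic curves and for many Jacobians (see Remark~\ref{history}). We show that the answer is negative for all infinite finitely generated fields of characteristic $p$ that are not global fields. More generally, we prove:

\begin{theorem}
\label{main}
Let $K$ be a finitely generated extension of transcendence degree $\geq 2$ of a field of characteristic $p$. There is a nonzero abelian variety $J/K$ such that $J(K^{\ab})$ is finite.
\end{theorem}

A field is \emph{ample}, or \emph{large}, if the rational points of every smooth connected variety over it are either absent or Zariski dense \cite{Pop96}. A finite extension of $K^{\ab}$ lies between $K_1$ and $K_1^{\ab}$ for some finite extension $K_1/K$. Applying the theorem to $K_1$ therefore gives:

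\begin{corollary}
\label{nonample}
For $K$ as in Theorem~\ref{main}, no finite extension of $K^{\ab}$ is ample.
\end{corollary}

Our $J$ is built from an abelian variety $A/\F$ that is \emph{acyclotomic}, meaning that $\End(A)\otimes\Q$ is a CM field of degree $2\dim A$ whose intersection with $\Q^{\ab}$ is $\Q$. The geometric content of Theorem~\ref{main} is that maps from abelian covers of a fixed surface to such an $A$ are accounted for by maps from curves.

\begin{theorem}[Eigenpoints come from curves]
\label{pencil}
Let $X/k$ be a smooth projective connected surface, and let $A$ be acyclotomic with $2\dim A > b_2(X)+1$. Let $L/k(X)$ be a finite abelian extension with group $\Delta$, and let $\chi:\Delta \to \mu_n \subset \Z[\zeta_n]$ be a surjective character. Put $B = A \otimes_\Z \Z[\zeta_n]$ and
\[ B(L)^\chi = \{u \in B(L) \mid \delta(u) = \chi(\delta)u \text{ for all } \delta \in \Delta\}.\]
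Then the compositum of the fields $k(u)$, for $u \in B(L)^\chi$, has transcendence degree $\leq 1$ over $k$.
\end{theorem}

The condition on $A$ does not involve $L$, and $L$ may be wildly ramified. Applied to ruled surfaces, Theorem~\ref{pencil} also yields a statement in one variable.

\begin{theorem}[The projective line]
\label{line}
Let $\mathcal{A}/k$ be a principally polarized abelian variety of dimension $g \geq 4$ lying over the generic point of the moduli space $A_{g,\F}$. Then
\[ \mathcal{A}(k(t)^{\ab}) = \mathcal{A}(k). \]
Moreover, the conclusion of Theorem~\ref{main} holds for $K=k(t)$ whenever $k$ has transcendence degree $\geq 10$ over $\F$.
\end{theorem}

\begin{remark}[Earlier work on the question]
\label{history}
Frey and Jarden treated elliptic curves over $\Q$. Positive results for Jacobians of abelian covers of the line are due to Rosen--Wong \cite{RW02} and, over Hilbertian fields, to Petersen \cite{Pet06}; see \cite{CI24} for recent work over number fields. Fehm and Petersen \cite{FP10,FP19} proved that ranks are infinite over ample fields that are not algebraic over a finite field. Whether $\Q^{\ab}$ is ample is \cite[Question I]{BF13}. We know of no published example of an infinite finitely generated field for which the Frey--Jarden question has a negative answer.
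\end{remark}

\begin{remark}[Earlier work on pencils]
The model for Theorem~\ref{pencil} is de Franchis's theorem that the Albanese image of a complex double plane has dimension $\leq 1$ \cite{dF04}. For cyclic covers of higher degree there are exceptions with cyclotomic complex multiplication; see \cite{Lib12,ACL17}. Every abelian variety over $\F$ has complex multiplication, which is why we impose the acyclotomic condition. The passage from Theorem~\ref{pencil} to Theorem~\ref{line} follows Pirola's proof \cite{Pir89} that a generic complex abelian variety of dimension $\geq 3$ contains no hyperelliptic curve; compare \cite{OdJ96} for hyperelliptic curves in characteristic $p$.
\end{remark}

\begin{remark}[What is not proved]
Our arguments need a surface. They say nothing about global function fields, nor about the original question over $\Q$.
\end{remark}

Here is an outline of the proof of Theorem~\ref{pencil}. An element of $B(L)^\chi$ is a map $u:Y \to B$ from a model of $L$. As in de Franchis's argument, a class in $H^1(Y)$ of type $\chi$ times a class of type $\chi^{-1}$ is $\Delta$-invariant, and a count of Frobenius eigenvalues shows that one such product $a \cup b$ is zero. Over $\mathbf{C}$ one would now integrate differential forms to obtain a pencil. We pass instead to the $\Z_\ell$-tower over $Y$ defined by $a$. The relation $a \cup b=0$ and the theory of weights make $b_1$ grow linearly with the degree in this tower. But complex multiplication identifies the tower with the one obtained by iterating an expanding isogeny of $B$. If $u(Y)$ were a surface, the covers would contain curves of relatively small genus that carry all of $H^1$, and the growth would be sublinear.

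\section{Acyclotomic abelian varieties}

This section shows that acyclotomic abelian varieties exist in arbitrarily large dimension, and records the properties of $A \otimes \Z[\zeta_n]$ that we need. We use two results of Tate and Honda \cite{Tat66,Tat71}. First, for an abelian variety over $\F_q$, the centre of the endomorphism algebra is generated by Frobenius, and it is the whole algebra if the characteristic polynomial of Frobenius is irreducible. Second, every Weil $q$-number $\varpi$ is the Frobenius of a simple abelian variety over $\F_q$. The dimension of this variety is $\frac12[\Q(\varpi):\Q]$ provided that $\Q(\varpi)$ has no real place and $v(\varpi)/v(q) \in \{0,1\}$ for all $v \mid p$; in that case it is ordinary.

\begin{lemma}
\label{exist}
For every odd prime $g$, there is an ordinary acyclotomic abelian variety of dimension $g$.
\end{lemma}

\begin{proof}
Pick distinct primes $r_1,r_2 \neq p$. By weak approximation and Krasner's lemma, there is a monic polynomial of degree $g$ over $\Q$ that splits into distinct linear factors over $\R$ and over $\Q_p$, is irreducible over $\Q_{r_1}$, and has irreducible factors of degrees $1$ and $g-1$ over $\Q_{r_2}$. It defines a totally real field $E_0$ of degree $g$ in which $p$ splits completely. The two places $w_1,w_2$ above $r_2$ have degrees $1$ and $g-1$, so $E_0/\Q$ is not Galois.

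Choose a totally negative $d \in E_0$ that is a square at $w_1$ and at each place above $p$, and is a uniformizer at $w_2$. Then $E=E_0(\sqrt{d})$ is a CM field in which $p$ splits completely. It contains no imaginary quadratic field $\Q(\sqrt{c})$. Indeed, $d/c$ would be a square in $E_0$, so $c$ would be a square in $(E_0)_{w_1}=\Q_{r_2}$, and then $d$ would be a square at $w_2$. Every subfield of $E$ is totally real or CM, and $g$ is prime, so the subfields are exactly $\Q$, $E_0$ and $E$. Hence $E \cap \Q^{\ab}=\Q$.

Write $p\mathcal{O}_E=\mathfrak{a}\overline{\mathfrak{a}}$ with $\mathfrak{a}$ and $\overline{\mathfrak{a}}$ coprime, and choose $h \geq 1$ with $\mathfrak{a}^h=(\alpha)$ principal. The element $\varpi=p^h\alpha/\overline{\alpha}$ generates $\mathfrak{a}^{2h}$ and is a Weil $p^{2h}$-number. No positive power of $\varpi$ is real, so each such power generates $E$. By the results just recalled, $\varpi$ defines an ordinary abelian variety of dimension $g$ whose endomorphism algebra over every finite extension of the ground field is $E$.
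\end{proof}

\begin{construction}[Cyclotomic multiplication]
\label{cyc}
Let $A$ be acyclotomic, and put $E=\End(A)\otimes\Q$. The abelian variety $B=A\otimes_\Z\Z[\zeta_n] \simeq A^{\varphi(n)}$ carries an action of $R=\End(A)\otimes_\Z\Z[\zeta_n]$. Since $E \cap \Q(\zeta_n)=\Q$, the ring $R$ is an order in a \emph{field}
\[ F=E\otimes_\Q\Q(\zeta_n), \qquad [F:\Q]=2\dim B.\]
We also write $A$ and $B$ for their base changes to $k$. This base change does not alter endomorphism rings.
\end{construction}

\begin{lemma}
\label{generate}
In the setting of Theorem~\ref{pencil}, let $u \in B(L)^\chi$ be nonconstant, and let $W \subset B$ be the closure of its image. Then $W-W$ generates $B$.
\end{lemma}

\begin{proof}
The points $u$ and $\delta(u)$ have the same image in $B$, so $\zeta_nW=W$. Thus $W-W$ generates a nonzero abelian subvariety $B'$ that is stable under $\zeta_n$. As $B'$ is the image of an endomorphism of $B$, and $\End(A)$ is central in $\End(B)$, it is stable under all of $R$. So the field $F$ embeds in $\End(B')\otimes\Q$, which forces $2\dim B' \geq [F:\Q]=2\dim B$.
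\end{proof}

\begin{construction}[Decomposition into eigenpoints]
\label{fourier}
Let $A/k$ be any abelian variety, and let a finite abelian group $\Delta$ act on a field $L \supset k$ by $k$-automorphisms. For $P \in A(L)$ and a character $\chi$ of $\Delta$ of order $n$, put
\[ u_\chi(P)=\sum_{\delta \in \Delta}\delta(P)\otimes\chi(\delta)^{-1} \in (A\otimes\Z[\zeta_n])(L)^\chi.\]
If $\chi$ runs through representatives of the Galois conjugacy classes of characters, orthogonality gives
\begin{equation}
\label{inversion}
|\Delta| \cdot P=\sum_\chi(1\otimes\mathrm{Tr}_{\Z[\zeta_n]/\Z})\big(u_\chi(P)\big).
\end{equation}
\end{construction}

\section{Betti numbers in towers}

This section contains the two estimates for $b_1$, and the criterion for a map to have one-dimensional image that results from comparing them. That linear growth of $b_1$ should come from a map to a curve is familiar in K\"ahler geometry from Gromov's work \cite{Gro89}.

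\subsection{An upper bound}

\begin{definition}[Expanding isogenies]
An \'etale isogeny $\beta:B \to B$ of an abelian variety is \emph{expanding} if $\beta^{-m} \to 0$ in $\End(B)\otimes\R$ as $m \to \infty$.
\end{definition}

\begin{proposition}[Expansion makes $H^1$ small]
\label{upper}
Let $Y/k$ be a smooth projective connected surface, and let $u:Y \to B$ be a morphism to an abelian variety with $\dim u(Y)=2$. Let $\beta$ be an expanding isogeny of $B$, and put $Y_m=Y\times_{B,\beta^m}B$. Then
\[ \limsup_{m \to \infty}\frac{b_1(Y_m)-2b_0(Y_m)}{\deg\beta^m} \leq 0.\]
\end{proposition}

\begin{proof}
Write $e_m:Y_m \to Y$ and $u_m:Y_m \to B$ for the projections, so that $\beta^mu_m=ue_m$. Fix a very ample divisor $\Theta$ on $B$, and an ample divisor $H$ on $Y$ such that $H-K_Y$ is ample. Put $N=u^*\Theta$ and $N_m=u_m^*\Theta$.

Let $\epsilon>0$. The quadratic map $\gamma \mapsto \gamma^*\Theta$ extends continuously to a map $\End(B)\otimes\R \to \mathrm{NS}(B)\otimes\R$. Hence $\epsilon\Theta-(\beta^{-m})^*\Theta$ is ample for $m \gg 0$. Pulling back along $\beta^mu_m$, we find that
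\begin{equation}
\label{small}
\epsilon\, e_m^*N-N_m \quad \text{is nef for } m \gg 0.
\end{equation}

Let $Z$ be a connected component of $Y_m$. Its image under $u_m$ is a surface. By Bertini's irreducibility theorem \cite[Th\'eor\`eme 6.3]{Jou83}, which holds for every morphism from an irreducible variety with image of dimension $\geq 2$, the pullback to $Z$ of a general member of $|\Theta|$ has the form $cC$, with $C$ an integral curve and $c \geq 1$. In particular, $C$ is nef and $C^2>0$.

No nonconstant map from $Z$ to an abelian variety contracts $C$. Indeed, the pullback $D$ of an ample class would satisfy $D \cdot C=0$ and $D^2 \geq 0$, so it would be numerically trivial by the Hodge index theorem. The Jacobian of the normalization of $C$ therefore surjects onto $\Alb(Z)$. Using adjunction and $K_Z=e_m^*K_Y|_Z$, we obtain
\[ b_1(Z)=2\dim\Alb(Z) \leq 2+C^2+K_Z\cdot C \leq 2+(N_m|_Z)^2+e_m^*H\cdot N_m|_Z.\]
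Summing over $Z$ and using \eqref{small} gives, for $m \gg 0$,
\[ b_1(Y_m)-2b_0(Y_m) \leq \deg(\beta^m)\,(\epsilon^2N^2+\epsilon\, H\cdot N).\]
As $\epsilon$ was arbitrary, the proposition follows.
\end{proof}

\subsection{A lower bound}

Let $Y/\F$ be smooth, projective and connected. Fix a model over $\F_q$ with a rational base point, and let $\Fr:Y \to Y$ be its Frobenius endomorphism. An algebraic number has \emph{weight} $w$ if all its complex absolute values equal $q^{w/2}$. By Deligne \cite{Del74}, the eigenvalues of $\Fr^*$ on $H^n(Y,\Q_\ell)$ have weight $n$.

The next statement is an instance of the principle that weights kill higher obstructions \cite[\S 5.3]{Del80}. It is an $\ell$-adic relative of the results of Green--Lazarsfeld \cite{GL91}; see also \cite{EK21}.

\begin{proposition}[Classes killed by $a$ persist along $a$]
\label{lower}
Let $a \in H^1(Y,\Z_\ell)=\mathrm{Hom}(\pi_1(Y),\Z_\ell)$ be a nonzero eigenvector of $\Fr^*$. Assume that $a \cup b=0$ for some $b \in H^1(Y,\Q_\ell)$ not in $\Q_\ell a$. Then
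\[ H^1(Y,\psi\circ a) \neq 0\]
for every character $\psi:\Z_\ell \to \overline{\Q}_\ell^{\times}$ of finite order.
\end{proposition}

\begin{proof}
Let $\Lambda=\Z_\ell[[T]]$, and consider the rank one $\Lambda$-local system on $Y$ with monodromy $\gamma \mapsto (1+T)^{a(\gamma)}$. Its cohomology is represented by a bounded complex $C$ of finite free $\Lambda$-modules, compatibly with base change along continuous maps from $\Lambda$ to finite $\Z_\ell$-algebras. (This is the usual limit of the perfect complexes attached to the finite quotients of $\Lambda$; see \cite{GaL96,EK21}.) By semicontinuity, it suffices to prove that $H^1(C\otimes_\Lambda\mathrm{Frac}(\Lambda)) \neq 0$.

Put $t=\log(1+T)$, so that $\Lambda \subset \Q_\ell[[t]]$. Let $\mathcal{R}_j$ be the local system with fibre $\Q_\ell[t]/t^j$ and monodromy $\exp(a(\gamma)t)$. Its cohomology is computed by $C\otimes_\Lambda\Q_\ell[t]/t^j$. If the generic $H^1$ of $C$ were zero, then $\dim H^1(Y,\mathcal{R}_j)$ would be bounded in $j$, since $\Q_\ell[[t]]$ is a discrete valuation ring. We shall show that this dimension is at least $j$ for every $j \geq 2$.

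First, we lift $b$ to $H^1(Y,\mathcal{R}_j)$. Write $\Fr^*a=\alpha a$, so $\alpha$ has weight $1$. The monodromy of $\Fr^*\mathcal{R}_j$ is $\exp(\alpha a(\gamma)t)$, and the substitution $t \mapsto \alpha^{-1}t$ is an isomorphism $\Fr^*\mathcal{R}_j \simeq \mathcal{R}_j$ respecting the $t$-adic filtration. This gives compatible Frobenius operators on the cohomology of the subquotients for this filtration. On
\[ H^n(Y,t^i\mathcal{R}_j/t^{i+1}\mathcal{R}_j)=H^n(Y,\Q_\ell) \qquad (0 \leq i<j),\]
the operator is $\alpha^{-i}\Fr^*$, and so has weight $n-i$. The obstruction to lifting $b$ is its boundary $\partial b \in H^2(Y,t\mathcal{R}_j)$, which lies in the sum of the generalized eigenspaces of weight $1$. The image of $\partial b$ in $H^2(Y,t\mathcal{R}_j/t^2\mathcal{R}_j)$ is $\pm\, a \cup b=0$. Hence $\partial b$ comes from $H^2(Y,t^2\mathcal{R}_j)$, where all weights are $\leq 0$. Therefore $\partial b=0$, and $b$ has a lift $\widetilde{b}$.

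Next, $t^{j-1}\widetilde{b}$ is the image of $b$ under the map
\[ H^1(Y,\Q_\ell)=H^1(Y,t^{j-1}\mathcal{R}_j) \to H^1(Y,\mathcal{R}_j).\]
The kernel of this map is the image of $H^0(Y,\mathcal{R}_{j-1})$. As $a \neq 0$, the latter group is spanned by $t^{j-2}$, whose boundary is $\pm a$. Since $b \notin \Q_\ell a$, it follows that $t^{j-1}\widetilde{b} \neq 0$. Thus $\widetilde{b}$ generates a free $\Q_\ell[t]/t^j$-module, which has dimension $j$.
\end{proof}

Complex multiplication lets us apply both bounds to the same tower.

\begin{corollary}
\label{criterion}
Let $B/\F$ and $R \subset F$ be as in Construction~\ref{cyc}. Assume that $\ell$ splits completely in $F$ and does not divide $[\mathcal{O}_F:R]$. Let $u:Y \to B$ be a morphism from a smooth projective connected surface over $\F$, and let $a \in H^1(B,\Q_\ell)$ be an eigenvector for $F$. If there is $b \in H^1(Y,\Q_\ell)$ such that $u^*a$ and $b$ are linearly independent and $u^*a \cup b=0$, then $\dim u(Y) \leq 1$.
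\end{corollary}

\begin{proof}
The Tate module $T_\ell B$ is free of rank one over $\mathcal{O}_F\otimes\Z_\ell$. It is thus a direct sum of modules $T_\lambda \simeq \Z_\ell$ indexed by the primes $\lambda \mid \ell$. After scaling, $a$ is the projection onto one $T_\lambda$.

We claim that there are $h \geq 1$ and $\beta \in R$ with $\beta\mathcal{O}_F=\lambda^h$ and $|\sigma(\beta)|>1$ for all $\sigma:F \to \mathbf{C}$. By Dirichlet's unit theorem, each principal ideal $\lambda^h$ has a generator $\beta$ for which
\[ \log|\sigma(\beta)|=\frac{h\log\ell}{[F:\Q]}+O(1) \quad \text{for all } \sigma,\]
with an error bounded independently of $h$. For large $h$ these numbers are positive. As $\beta$ is invertible modulo the integer $[\mathcal{O}_F:R]$, a power of it lies in $R$, and the claim follows.

The isogeny $\beta$ has degree $\ell^h$ and is expanding. It acts on $T_\lambda$ as $\ell^h$ times a unit, and invertibly on the other summands. So $Y_m=Y\times_{B,\beta^m}B$ is the $\Z/\ell^{hm}$-cover of $Y$ defined by $u^*a$, and
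\[ H^i(Y_m,\overline{\Q}_\ell)=\bigoplus_{\psi:\,\Z/\ell^{hm} \to \overline{\Q}_\ell^\times}H^i(Y,\psi\circ u^*a).\]
Choose $\F_q$ over which $u$ and the action of $R$ are defined and $Y$ has a point. Frobenius commutes with $R$, so $a$ and $u^*a$ are Frobenius eigenvectors. Proposition~\ref{lower} now gives $b_1(Y_m) \geq \ell^{hm}=\deg\beta^m$. On the other hand, $b_0(Y_m)$ is at most the index of the image of $u^*a$ in $\Z_\ell$, which is finite. By Proposition~\ref{upper}, $u(Y)$ is not a surface.
\end{proof}

\section{Eigenpoints come from curves}

This section is devoted to Theorem~\ref{pencil}, whose notation we keep. The main step concerns a single eigenpoint.

\begin{proposition}
\label{single}
For each $u \in B(L)^\chi$, the field $k(u)$ has transcendence degree $\leq 1$ over $k$.
\end{proposition}

\begin{proof}
Let $Y$ be the minimal resolution of the normalization of $X$ in $L$. This is a smooth projective surface with an action of $\Delta$ and an invariant morphism $\pi:Y \to X$, which is a $\Delta$-torsor over a dense open $U \subset X$. Since $Y$ is smooth, $u$ extends to a morphism $Y \to B$. Suppose that its image is a surface; equivalently, $(u^*\Theta)^2>0$ for an ample divisor $\Theta$.

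We may assume that $k=\F$. Indeed, spread out $X$, $U$, $Y$, $\pi$, $u$ and the action of $\Delta$ over an $\F$-variety, and specialize to a general closed point. This preserves all the properties above, as well as $b_2(X)$ and the equivariance of $u$.

By Lemma~\ref{generate}, the map $\Alb(Y) \to B$ is surjective, so $u^*$ is injective on $H^1$. Choose $\F_q$ over which all the data are defined, including $\End(A)$, the curves in $Y-\pi^{-1}U$, and an ample class on $X$. The Frobenius $\varpi$ of $A$ generates $E$, and the Frobenius of $B$ is $\varpi\otimes1$. Choose $\ell$ as in Corollary~\ref{criterion}. Then $H^1(B,\Q_\ell)$ has a basis of $F$-eigenvectors $a_{\tau,\iota}$, indexed by all pairs of embeddings
\[ \tau:E \to \Q_\ell, \qquad \iota:\Q(\zeta_n) \to \Q_\ell.\]

Fix $\tau$ and $\iota$, and let $\overline{\iota}$ be the embedding with $\overline{\iota}(\zeta_n)=\iota(\zeta_n)^{-1}$. As $\tau'$ runs over the embeddings other than $\tau$, the products $\tau(\varpi)\tau'(\varpi)$ take $2\dim A-1>b_2(X)$ distinct values. We may thus choose $\tau' \neq \tau$ so that $\mu=\tau(\varpi)\tau'(\varpi)$ is not an eigenvalue of Frobenius on $H^2(X,\Q_\ell)$. In particular, $\mu \neq q$. Consider
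\[ c=u^*a_{\tau,\iota} \cup u^*a_{\tau',\overline{\iota}} \in H^2(Y,\Q_\ell).\]
The group $\Delta$ acts on the two factors by inverse characters, so it fixes $c$. Frobenius multiplies $c$ by $\mu$, and hence also multiplies $\pi_*c \in H^2(X,\Q_\ell)$ by $\mu$. It follows that $\pi_*c=0$. On $\pi^{-1}U$ we then have $|\Delta|\,c=\pi^*\pi_*c=0$. So $c$ is a linear combination of classes of curves in $Y-\pi^{-1}U$. Frobenius multiplies these by $q \neq \mu$, and we conclude that $c=0$.

The two factors of $c$ are linearly independent, because $\tau \neq \tau'$ and $u^*$ is injective. This contradicts Corollary~\ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pencil}]
Suppose that the theorem fails. By Proposition~\ref{single}, there are then $u,u' \in B(L)^\chi$ whose images are dense in curves $W,W' \subset B$, and such that the image of $(u,u')$ is dense in $W\times W'$. The image of $u+u'$ is dense in $W+W'$. As $u+u' \in B(L)^\chi$, the same proposition shows that $W+W'$ is an irreducible curve. Thus $W+w'=W+W'$ for every $w' \in W'(k)$, and $W$ is stable under translation by $W'-W'$. By Lemma~\ref{generate} this forces $W=B$, which is impossible as $\dim B \geq \dim A \geq 2$.
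\end{proof}

\section{Pencils imply finiteness}

To deduce Theorem~\ref{main}, we twist $A$ by a Galois extension that does not come from a curve. The criterion we use for this is the fixed point obstruction from the theory of essential dimension \cite{RY00}.

\begin{lemma}
\label{sseven}
Let $K/k$ be finitely generated of transcendence degree $2$. There is a monic separable $f \in K[T]$ of degree $7$ whose splitting field $K'$ has the following properties.
\begin{enumerate}
\item $\Gal(K'/K)=S_7$.
\item If $k \subset M \subset K'$ is an $S_7$-stable subfield of transcendence degree $\leq 1$, then $A_7$ acts trivially on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r \in \{2,3\}$ different from $p$. Let $v_1,v_2$ be distinct divisorial valuations of $K/k$, with uniformizers $z_1,z_2$. Let $x,y$ be local parameters at a smooth closed point of a model of $K$, and let $v_3$ be the monomial valuation with $v_3(x)=1$ and $v_3(y)=\sqrt{2}$. Its value group is $\Z+\Z\sqrt{2}$ and its residue field is $k$. Fix distinct $c_1,\dots,c_5 \in k^\times$, and consider the separable polynomials
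\begin{align*}
f_1&=T^7+z_1T+z_1,\\
f_2&=(T^2+z_2T+z_2)\textstyle\prod_{i \leq 5}(T-c_i),\\
f_3&=(T^r-x)(T^r-y)\textstyle\prod_{i \leq 7-2r}(T-c_i).
\end{align*}
By weak approximation and Krasner's lemma, there is a monic $f \in K[T]$ that defines the same \'etale algebra as $f_i$ over the completion at $v_i$, for $i=1,2,3$. Its Galois group is transitive because of $v_1$, and contains a transposition because of $v_2$. Since $7$ is prime, this proves (1).

Let $w$ be an extension of $v_3$ to $K'$. Its residue field is $k$, and its decomposition group is $V \simeq (\Z/r)^2$. In (2), we may assume that $M$ is the function field of a smooth projective curve. The restriction of $w$ to $M$ is nontrivial, as $M$ does not embed over $k$ in the residue field. It therefore defines a point of the curve that is fixed by $V$. A finite group of order prime to $p$ that acts faithfully on a smooth connected curve and fixes a point is cyclic. Hence $S_7$ does not act faithfully on $M$. The kernel is a nontrivial normal subgroup, so it contains $A_7$.
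\end{proof}

\begin{proposition}[No new points]
\label{stable}
Let $K'/K$ be as in Lemma~\ref{sseven}, let $X$ be a smooth projective model of $K'$, and let $A$ be acyclotomic with $2\dim A>b_2(X)+1$. Then
\[ A(K'K^{\ab})=A(K^{\ab}).\]
\end{proposition}

\begin{proof}
Let $P \in A(L)$, where $L=K'L_0$ and $L_0/K$ is a finite abelian extension. Enlarge $L_0$ so that it contains the quadratic subextension of $K'/K$. Then $N=\Gal(L/L_0)$ maps isomorphically onto $A_7 \subset \Gal(K'/K)$. We must prove that $N$ fixes $P$.

The group $\Gal(L/K)$ embeds in $S_7\times\Gal(L_0/K)$, so its subgroup $\Delta=\Gal(L/K')$ is central. Let $\chi$ be a character of $\Delta$, and let $M_\chi \subset L$ be the compositum appearing in Theorem~\ref{pencil}. Since $\Delta$ is central, $B(L)^\chi$ and $M_\chi$ are stable under $\Gal(L/K)$. The field $M_\chi^\Delta \subset K'$ is then $S_7$-stable and has transcendence degree $\leq 1$. By Lemma~\ref{sseven}, $N$ fixes it pointwise. Thus $N$ acts on $M_\chi$ through $\Gal(M_\chi/M_\chi^\Delta)$, which is a quotient of $\Delta$. As $N$ is perfect, it acts trivially on $M_\chi$.

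In particular, $N$ fixes every $u_\chi(P)$. By \eqref{inversion}, it fixes $|\Delta|\cdot P$. So $\sigma \mapsto \sigma(P)-P$ is a cocycle on $N$ with values in the torsion of $A$, which is contained in $A(k)$. This cocycle is a homomorphism from a perfect group to an abelian group, and hence is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $t_1,\dots,t_d$ be a transcendence basis of $K$ over the given ground field $k_0$. Take $k$ to be the algebraic closure of $k_0(t_3,\dots,t_d)$ in $\overline{K}$, and put $\mathbf{K}=kK$. This field is algebraic over $K$, and finitely generated of transcendence degree $2$ over $k$. Choose $f \in \mathbf{K}[T]$ by Lemma~\ref{sseven}. Then use Lemma~\ref{exist} to choose $A$ as in Proposition~\ref{stable}.

Raising the coefficients of $f$ to a $p$-power raises its roots to the same power, and does not change its splitting field. We may therefore assume that $f$ and $A$ are defined over a finite separable extension $K_1 \subset \mathbf{K}$ of $K$. Put $K_2=K_1[T]/(f)$ and
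\[ J_1=\ker\big(\mathrm{Tr}:\mathrm{Res}_{K_2/K_1}A_{K_2} \to A_{K_1}\big), \qquad J=\mathrm{Res}_{K_1/K}J_1.\]
Geometrically, $J_1$ is the kernel of the sum map $A^7 \to A$. So $J_1$ and $J$ are nonzero abelian varieties.

Over $\mathbf{K}^{\ab}$, the polynomial $f$ has Galois group $A_7$ and is thus irreducible. If $\theta$ is a root, then $J_1(\mathbf{K}^{\ab})$ is the group of points of trace zero in $A(\mathbf{K}^{\ab}(\theta))$. By Proposition~\ref{stable}, all points of the latter group are defined over $\mathbf{K}^{\ab}$, so the trace is multiplication by $7$. Hence $J_1(\mathbf{K}^{\ab}) \simeq A[7](k)$ is finite. Finally, $K_1\otimes_KK^{\ab}$ is a finite product of copies of $K_1K^{\ab} \subset \mathbf{K}^{\ab}$. It follows that $J(K^{\ab})=J_1(K_1\otimes_KK^{\ab})$ is finite.
\end{proof}

\section{The analog for the projective line}

It remains to prove Theorem~\ref{line}. Here the second dimension is supplied by a curve in the moduli space. We need two facts about $A_{g,\F}$. By Faltings--Chai \cite[Chapter IV]{FC90}, it is irreducible with full symplectic $\ell$-adic monodromy, so the geometric generic abelian variety is simple. By Chai \cite{Cha95}, the $\ell$-power Hecke orbit of every ordinary point is Zariski dense.

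\begin{proof}[Proof of Theorem~\ref{line}]
Suppose that $\mathcal{A}(k(t)^{\ab})$ contains a nonconstant point. By \eqref{inversion}, there are a finite abelian cover $Y \to \mathbf{P}^1_k$ with group $\Delta$, a character $\chi$, and a nonconstant $\chi$-equivariant map $u:Y \to \mathcal{A}\otimes\Z[\zeta_n]$. One coordinate $Q:Y \to \mathcal{A}$ of $u$ is nonconstant. As $\mathcal{A}$ is simple, $Q^*$ is injective on $H^1$.

Spread these data out over an integral $\F$-variety $T$ dominating $A_{g,\F}$. We may assume that each fibre $Y_s$ is a smooth projective geometrically connected curve, and a Galois cover of $\mathbf{P}^1$ with group $\Delta$. The map $Q_s^*$ is injective for every geometric point $s$ of $T$; write $H_s \subset H^1(Y_s)$ for its image. Call $s$ \emph{special} if there is a finite separable map $Y_s \to \Gamma$ to a smooth curve of genus $\geq 2$ such that
\[ 0 \neq H^1(\Gamma) \cap H_s \neq H_s.\]

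The special points form a constructible subset of $T$. Indeed, Riemann--Hurwitz bounds the degree of such maps and the genus of $\Gamma$, so they all occur in a family of finite type over $T$; and the dimension of the intersection is locally constant on the base of this family. At a special point, $\mathcal{A}_s$ is not simple: the images of $\mathrm{Pic}^0(\Gamma)$ and $\mathrm{Pic}^0(\mathcal{A}_s)$ in $\mathrm{Pic}^0(Y_s)$ meet in a subgroup of dimension strictly between $0$ and $g$. So the generic point is not special, and after shrinking $T$ there are no special points. We now construct one.

By Lemma~\ref{exist}, there is an ordinary acyclotomic threefold $A$. After an isogeny, it is principally polarized. Let $\mathcal{E}$ be a non-isotrivial family of ordinary elliptic curves over an $\F$-curve, with a closed fibre $\mathcal{E}_0$. By Chai's theorem, the $\ell$-power Hecke orbit of $A\times\mathcal{E}_0^{g-3}$ meets the interior of the image of $T$. The corresponding quasi-isogeny extends along the family $A\times\mathcal{E}^{g-3}$ after a finite \'etale base change. We thus obtain a smooth projective curve $S/\F$, with generic point $\eta$, and a map $\eta \to T$ such that $\mathcal{A}_\eta$ is isogenous to $A_\eta\times\mathcal{E}_\eta^{g-3}$.

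Compose $u_\eta$ with the map induced by the surjection $\mathcal{A}_\eta \to A_\eta$. The result is a $\chi$-eigenpoint of $A\otimes\Z[\zeta_n]$ over the function field of $Y_\eta$, which is a $\Delta$-extension of the function field of $X=\mathbf{P}^1\times S$. Since $2\dim A=6>b_2(X)+1=3$, Theorem~\ref{pencil} applies. Let $s$ be a geometric point over $\eta$. We find that the composite $Y_s \xrightarrow{Q_s} \mathcal{A}_s \to A_s$ factors through $\Gamma_s$, for a smooth projective curve $\Gamma$ defined over $\F$.

It follows that $H^1(\Gamma_s) \cap H_s$ contains the image of $H^1(A)$; in particular, $\Gamma$ has genus $\geq 3$. But $H^1(\Gamma_s)$ does not contain $H_s$, as otherwise $\mathcal{E}_s$ would be an isogeny factor of the Jacobian of $\Gamma_s$ and would have its $j$-invariant in $\F$. Finally, $Y_s \to \Gamma_s$ is a separable map followed by a purely inseparable one, and the latter induces an isomorphism on $H^1$. So $s$ is special. This contradiction proves the first assertion.

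For the second assertion, note that $\dim A_{4,\F}=10$, so a fourfold $\mathcal{A}$ as in the theorem exists over $k$. The substitutions $z \mapsto 1/z$ and $z \mapsto 1-z$ generate a faithful action of $S_3$ on $k(z)$. By L\"uroth's theorem, its fixed field can be identified with $K=k(t)$. Let $K_2/K$ be a cubic subextension, and put
\[ J=\ker\big(\mathrm{Tr}:\mathrm{Res}_{K_2/K}\mathcal{A}_{K_2} \to \mathcal{A}_K\big),\]
an abelian variety of dimension $8$. The algebra $K_2\otimes_KK^{\ab}$ is a subfield of $k(z)^{\ab}$, so all points of $\mathcal{A}$ over it are constant by the first assertion. Hence $J(K^{\ab}) \simeq \mathcal{A}[3](k)$ is finite.
\end{proof}

\end{document}
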